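\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm2}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
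\newcommand{\ps}[1]{\llbracket #1 \rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title{The torsion conjecture over large\\ $p$-adic Lie extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{The torsion conjecture}

In \cite{Ma}, Mazur conjectured that the Selmer group of an abelian variety with ordinary reduction at a prime $p$ is cotorsion over the cyclotomic $\Zp$-extension of any number field. The same is expected over every $p$-adic Lie extension that contains the cyclotomic one (see \cite{Ha}, \cite{CH}, \cite{OV}). This torsion conjecture underlies the noncommutative main conjectures of \cite{CFKSV} and \cite{FK}, since only a torsion module has a characteristic element. Duality and descent over such extensions are understood in great generality, by the work of Nekov\'a\v{r} \cite{Ne} and of Lim and Sharifi \cite{LS}, but they do not determine the rank. In this paper, we deduce the conjecture from the finiteness of Tate-Shafarevich groups, for every ordinary abelian variety over every number field, provided that the extension is large in an explicit sense.

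Let us fix some terminology. A $p$-adic Lie extension $F_\infty$ of a number field $F$ is a Galois extension, unramified outside a finite set of primes, whose group $G$ is a compact $p$-adic Lie group. We call an abelian variety $A$ over $F$ \emph{ordinary} if, at each prime over $p$, its semistable reduction over a finite extension has ordinary abelian part. Thus, potentially good ordinary and potentially multiplicative reduction are both allowed. The Pontryagin dual $X(A/F_\infty)$ of the $p$-primary Selmer group $\Sel(A/F_\infty)$ is finitely generated over $\La(G)=\Zp\ps{G}$. Its rank is a rational number $\rank_G X(A/F_\infty)$, which the conjecture asserts to be zero.

Mazur's conjecture is known for elliptic curves over $\Q$ and abelian $F$, by theorems of Kato \cite{Ka}, Rubin \cite{Ru} and Rohrlich \cite{Ro}. It also holds if $\Sel(A/F)$ is finite and the reduction is good \cite{Ma}. From the cyclotomic case, one can ascend through solvable pro-$p$ extensions \cite{HV}, \cite{HO}, or through general pro-$p$ extensions if a $\mu$-invariant vanishes \cite{CH}; see \cite[Section 3]{HL} for further references. Each of these results needs either automorphic forms or some knowledge of the particular Selmer group. Neither is available for a general pair $(A,F)$.

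We write (Fin) for the following statement about $A$ and $F$.
\begin{enumerate}
\item[(Fin)] The $p$-primary part of the Tate-Shafarevich group of $A$ is finite over every finite extension of $F$.
\end{enumerate}
The finiteness of Tate-Shafarevich groups is the subject of a recent theorem of OpenAI, which is quoted and applied in \cite[Section 1]{Ge}. Granting that theorem, all of our results are unconditional. As we have not examined its proof, we display (Fin) wherever it is used.

For a number field $K$, let $\wt K$ be the compositum of its $\Zp$-extensions. Set $c_0=2+2\sqrt3=5.46\ldots$. Our main result reads as follows (see Theorem \ref{main}).

\begin{thm2}
Let $A$ be an ordinary abelian variety of dimension $g$ over $F$ that satisfies \emph{(Fin)}. Let $F_\infty$ be a $p$-adic Lie extension of $F$ with group $G$, and suppose that $F_\infty$ contains $\wt K$ for a CM field $K$. Then
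\[
\rank_G X(A/F_\infty)\le c_0\,g\,\frac{[F:\Q]}{[K:\Q]}.
\]
If $G$ is a torsion-free pro-$p$ group and $[K:\Q]>c_0\,g\,[F:\Q]$, then $X(A/F_\infty)$ is a torsion $\La(G)$-module.
\end{thm2}

The last two hypotheses are easy to meet together. Indeed, if $K=\Q(\mu_{p^n})$ with $n\ge2$, then $\Gal(\wt K/\Q(\mu_{2p}))$ is a torsion-free pro-$p$ group however large $n$ may be. There is no condition on $p$, on the signature of $F$, on the endomorphisms or Galois image of $A$, or on any $\mu$-invariant. No automorphy is assumed, and no auxiliary ramification is introduced.

The theorem rests on a statement about Mordell-Weil groups that does not require (Fin) (see Theorem \ref{generic}).

\begin{thm2}
Let $B$ be an ordinary abelian variety over a CM field $K$, and let $\Ga=\Gal(\wt K/K)$. There is a nonzero $f\in\La(\Ga)$ such that every finite order character $\chi$ of $\Ga$ with $\chi(f)\ne0$ occurs in $B(\wt K)\ot\Qpb$ with multiplicity at most $c_0\dim B$.
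\end{thm2}

What matters is that this bound is independent of $K$. It arises as follows. At a generic $\chi$, all Selmer classes deform in every direction in the character space of $\Ga$, so the corresponding $p$-adic height pairings vanish on the $\chi$-part of the Mordell-Weil group. Over a CM field, one of these directions involves only two of the $[K:\Q]$ embeddings of $K$. The vanishing of its height pairing places many algebraic points of a large semi-abelian variety on an analytic subgroup of small dimension, and transcendence theory limits their number. This gives a bound but not a vanishing. The vanishing comes from the noncommutative theory: over a torsion-free pro-$p$ group the rank is an integer, and the bound makes it less than one.

Several of the ingredients are classical. The link between universal norms and the degeneracy of heights is due to Schneider \cite{Sc} and to Mazur and Tate \cite{MT}, and our treatment follows Nekov\'a\v{r}'s description of heights as Bockstein maps \cite[Chapter 11]{Ne}. Transcendence was applied to $p$-adic heights by Bertrand \cite{Be}, for elliptic curves with complex multiplication. The transcendence estimate that we use is Waldschmidt's \cite{Wa}, and the comparison of Iwasawa ranks with ranks at finite level goes back to Harris \cite{Ha}. Our contribution is the bound that is uniform in $K$ and its combination with the integrality of the rank.

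We stress that we do not prove the conjecture for the cyclotomic $\Zp$-extension itself, or for $F(A[p^\infty])$ alone. The cyclotomic height involves every embedding, so the method gains nothing there from enlarging the field.

\subsection{Some applications}

Let $A$ be an ordinary abelian variety of dimension $g$ over an arbitrary number field $F$, and suppose that (Fin) holds. Take any $n$ with
\[
p^{n-1}\ge 11\,g\,[F:\Q],
\]
and set $L=F(\mu_{p^n})$. Then the Selmer group of $A$ is cotorsion over $\wt L$ (Corollary \ref{layers}). It follows that the assertion of Mazur's conjecture holds over every $\Zp$-extension of $L$ outside of a hypersurface, and that $A$ has finite rank over each of them (Corollary \ref{lines}). The integer $n$ depends on $A$ only through its dimension. Consequently, a single $\Zp$-extension of $\Q(\mu_{p^n})$, chosen at random, serves for all ordinary abelian varieties of bounded dimension over all fields of bounded degree.

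If $F$ is itself a CM field, then less is needed. For instance, for an ordinary elliptic curve and $p\ge7$, the main theorem applies with $K$ the first layer of the cyclotomic $\Zp$-extension of $F$ and $F_\infty=\wt K$.

In the noncommutative setting, an arbitrary $p$-adic Lie extension, such as $F(A[p^\infty])$, satisfies the torsion conjecture once the $\Zp$-extensions of $\Q(\mu_{p^m})$ are adjoined to it for $m$ large (Corollary \ref{enlarge}). The conjecture also holds over the Kummer extension generated by the $p$-power roots of the $p$-units of $\Q(\mu_{p^m})$ for large $m$, and over the two-dimensional extension $F(\mu_{p^\infty},u^{1/p^\infty})$ for every such unit $u$ outside of a hypersurface (Corollary \ref{kummer}).

\section{Preliminaries}

Throughout, $p$ is any prime, and we fix an embedding $\overline\Q\subset\Qpb$. The letter $c$ with no subscript is reserved for complex conjugation.

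\subsection{Ranks over Iwasawa algebras}

Let $G$ be a compact $p$-adic Lie group and $X$ a finitely generated $\La(G)$-module. If $G_0$ is an open torsion-free pro-$p$ subgroup, then $\La(G_0)$ is a Noetherian domain \cite{Laz}, \cite{Neu}, so it has a skew field of fractions $Q(G_0)$. The number
\[
\rank_GX=[G:G_0]^{-1}\dim_{Q(G_0)}Q(G_0)\ot_{\La(G_0)}X
\]
does not depend on $G_0$, and $X$ is called torsion if it is zero. In particular, \emph{$\rank_GX$ is an integer if $G$ is a torsion-free pro-$p$ group}.

We need the asymptotic formula of Harris \cite{Ha} in a form that allows arbitrarily deep subgroups.

\begin{lem}\label{harris}
Let $G_0$ be an open uniform subgroup of $G$, and set $G_m=G_0^{p^m}$. There is a constant $c_1$ such that
\[
\bigl|\rank_{\Zp}X_U-[G:U]\rank_GX\bigr|\le c_1p^{-m}[G:U]
\]
for every $m\ge0$ and every open normal subgroup $U$ of $G_0$ contained in $G_m$.
\end{lem}

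\begin{proof}
We may take $G=G_0$. Write $\La=\La(G)$, $e=\dim G$ and $\delta=\rank_GX$. There are maps $\La^\delta\to X$ and $X\to\La^\delta$ with torsion cokernels. It therefore suffices to treat torsion modules, and hence the modules $\La/\La f$ with $f\ne0$. Dividing $f$ by $p$ does not change $\rank_{\Zp}X_U$, so we may assume that $f$ has nonzero image $\bar f$ in $\Fp\ps G$. Nakayama's lemma for the $p$-group $G_m/U$ gives
\[
\rank_{\Zp}X_U\le\dim_{\Fp}(X/p)_U\le[G_m:U]\dim_{\Fp}(X/p)_{G_m}.
\]
The graded ring of $\Fp\ps G$ is $\Fp[x_1,\dots,x_e]$ by \cite[Theorem 7.24]{DDMS}. The graded module of $(X/p)_{G_m}$ is cyclic, and it is killed by the $x_i^{p^m}$ and by the symbol of $\bar f$. It is thus spanned by the monomials with exponents less than $p^m$ that are not divisible by the leading monomial of that symbol. There are $O(p^{(e-1)m})$ of these, while $[G:G_m]=p^{em}$.
\end{proof}

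The next lemma is used only in Section \ref{small}. Its first part is a familiar consequence of solvability (cf.\ \cite{BH}, \cite{HV}).

\begin{lem}\label{quotient}
Suppose that $G=H\rtimes\Ga$, where $H\cong\Zp^k$ with $k\ge1$ and $\Ga$ is either trivial or isomorphic to $\Zp$.
\begin{enumerate}
\item[$(a)$] We have $\rank_GX\le\rank_\Ga X_H$.
\item[$(b)$] Suppose that $\Ga$ acts on $H$ by scalars and that $X$ is torsion. There is a nonzero polynomial function $\Phi$ on $\Hom(H,\Qp)$, with $\Phi(0)=0$, such that $X_{\ker a}$ is a torsion $\La(G/\ker a)$-module whenever $\Phi(a)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Present $X$ on $t$ generators, and let $s=\rank_\Ga X_H$. The relation matrix has a square submatrix of size $t-s$ whose image over $\La(\Ga)$ has nonzero determinant. Let $J$ be the kernel of $\La(G)\to\La(\Ga)$. Each $J^i/J^{i+1}$ is a free right $\La(\Ga)$-module, and $\bigcap_iJ^i=0$. Right multiplication by the submatrix is therefore injective on $\La(G)^{t-s}$. Hence the module of relations has rank at least $t-s$.

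(b) It suffices to treat $X=\La(G)/\La(G)f$ with $f\ne0$. View $f$ as a measure on $H\times\Ga$. Powers of linear forms span the polynomial functions on $H$, which are dense in the continuous functions. So there are an integer $i\ge0$ and a continuous function $\phi$ on $\Ga$ for which
\[
a\longmapsto\int a(h)^i\phi(\gamma)\,df(h,\gamma)
\]
is a nonzero polynomial. Let $\Phi$ be its product with a nonzero linear form. If $\Phi(a)\ne0$, then $f$ has nonzero image in the domain $\La(G/\ker a)$.
\end{proof}

\subsection{Ordinary abelian varieties over local fields}

Let $k$ be a finite extension of $\Qp$, with absolute Galois group $G_k$ and inertia group $I_k$. Let $A$ be an ordinary abelian variety of dimension $g$ over $k$, and set $V=V_pA$. Choose a finite Galois extension $k'/k$ over which $A$ is semistable. The formal group $\hat A$ of the N\'eron model over $\cO_{k'}$ is of multiplicative type. We set $V^+=V_p\hat A$ and $V^-=V/V^+$.

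The group $I_{k'}$ acts on $V^+$ through the cyclotomic character. Hence $V^+$ is Lagrangian for any polarization, so that $I_{k'}$ acts trivially on $V^-$. These properties characterize $V^+$. It is therefore $G_k$-stable and functorial in $A$, and we have $V^+(-1)\cong(V^-)^*$. We write $A[p^\infty]^-$ for the corresponding quotient of $A[p^\infty]$. All Kummer maps are denoted by $\kappa$.

\begin{lem}\label{local}
The image of $A(k)$ in $H^1(k,V^-)$ is zero. The kernel of
\[
H^1(k,A[p^\infty])\lra H^1(k,A[p^\infty]^-)
\]
contains $A(k)\ot\Qp/\Zp$, and the quotient has corank at most $g$.
\end{lem}

\begin{proof}
The first claim can be checked over $k'$, where a multiple of any point lies in the $p$-divisible formal group $\hat A$. The containment follows from it. The group $A(k)\ot\Qp/\Zp$ has corank $g[k:\Qp]$. The kernel has corank at most $\dim H^1(k,V^+)$, and this is at most $g[k:\Qp]+g$ by the Euler characteristic formula.
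\end{proof}

Now let $\cG$ be an extension of $A$ by a split torus $T$ over $k$, and set $W=V_p\cG$. The following is a form of the canonical splitting of \cite{Sc} and \cite{MT}.

\begin{lem}\label{splitting}
Suppose that $(V^-)^{I_k}=0$. Then $V^+$ has a unique $G_k$-equivariant lifting $s\colon V^+\to W$, and the map
\[
H^1(k,V_pT)\lra H^1(k,W/sV^+)
\]
is injective. Moreover, there are a compact open subgroup $\cK$ of $\cG(k)$ and a $\Qpb$-linear retraction
\[
\ell\colon\Lie\cG\ot_k\Qpb\lra\Lie T\ot_k\Qpb
\]
with the following property. For $y\in\cK$, the image of $\kappa(y)$ in $H^1(k,W/sV^+)$ comes from a class $\beta(y)\in T(\cO_k)\hat\ot\Qp\subset H^1(k,V_pT)$, and $\log\beta(y)=\ell(\log y)$.
\end{lem}

\begin{proof}
Over $\cO_{k'}$, the group $\cG$ prolongs to an extension by $T$ of the identity component of the N\'eron model of $A$ (see \cite[I.5]{MM}). The formal group $\hat\cG$ of this model is an extension of $\hat A$ by $\hat T$, so it is of multiplicative type. Its rational Tate module is the inverse image $W^+$ of $V^+$ in $W$. Thus $I_k$ acts on $W^+(-1)$ through a finite quotient. As $V^+(-1)\cong(V^-)^*$ has no invariants, the invariants of $W^+(-1)$ are exactly $V_pT(-1)$. Averaging over $I_k$ then gives the unique $G_k$-equivariant retraction $\pi\colon W^+\to V_pT$, and its kernel is $sV^+$. The injectivity holds because $H^0(k,V^-)=0$.

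By Tate's theorem \cite{Ta}, some multiple $p^a\pi$ is induced by a homomorphism $\phi\colon\hat\cG\to\hat T$ over $\cO_{k'}$. Set $\ell=p^{-a}d\phi$ and $\cK=\cG(k)\cap\hat\cG(\cO_{k'})$. The subgroup $\hat\cG(\cO_{\bar k})$ of $\cG(\bar k)$ is $p$-divisible, and it is $G_k$-stable by the uniqueness of semi-abelian models. Taking $p$-power roots of $y\in\cK$ inside it, we obtain a class $\kappa^+(y)\in H^1(k,W^+)$ that lifts $\kappa(y)$. Then $\beta(y)=\pi\kappa^+(y)$ has the required image. Its restriction to $k'$ is $p^{-a}\kappa(\phi(y))$. So it has valuation zero, and its logarithm is $p^{-a}\log\phi(y)=\ell(\log y)$.
\end{proof}

\subsection{Logarithms on semi-abelian varieties}

The estimate below is a special case of the $p$-adic form of a theorem of Waldschmidt \cite{Wa}. Since we want the exact constant, we give a proof by Laurent's method of interpolation determinants \cite{La}.

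Let $\cH$ be a semi-abelian variety of dimension $d$ over a number field $K$. We fix a projective embedding of $\cH$ over $K$ as in \cite{Se}, and we use two facts about it.
\begin{enumerate}
\item[(H)] For fixed $y_1,\dots,y_r\in\cH(K)$, the point $\sum s_iy_i$ has logarithmic Weil height $O(S^2)$ if $0\le s_i\le S$ and $S\ge1$ \cite{Se}.
\item[(Z)] Let $\Sigma$ be a finite subset of $\cH(\overline\Q)$ containing $0$. If a form of degree $D$ vanishes on all sums of $d$ elements of $\Sigma$ but not on $\cH$, then there is a proper algebraic subgroup modulo which $\Sigma$ has $O(D^d)$ elements. The implied constant depends only on the embedded group (\cite{MW}, \cite[Th\'eor\`eme 2.1]{Ph}).
\end{enumerate}
Let $k$ be the closure of $K$ in $\Qpb$.

\begin{prop}\label{transcendence}
Let $Y\subset\cH(K)$ be free of rank $r\ge1$ and contained in a compact subgroup of $\cH(k)$. Suppose that every nonzero element of $Y$ generates a Zariski dense subgroup of $\cH$. If $\log Y$ lies in a subspace of $\Lie\cH\ot_K\Qpb$ of dimension $n$, then $r(d-n)\le2nd$.
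\end{prop}

\begin{proof}
Let $z$ be a system of coordinates on the $k$-span of $\log Y$, which has dimension at most $n$. Choose projective coordinates $X_0,\dots,X_M$ with $X_0\ne0$ at the origin of $\cH$. After rescaling $z$ and the $X_i$ by powers of $p$, we may assume that the functions $(X_i/X_0)\circ\exp$ are given by series in $\cO_k\ps z$. After replacing $Y$ by a subgroup of finite index, we may assume that each $y\in Y$ is the exponential of a point with coordinates in $p\cO_k$.

For large $D$, choose a maximal set of monomials of degree $D$ that are linearly independent on $\cH$. Their number $N$ has order of magnitude $D^d$. Every proper algebraic subgroup of $\cH$ meets $Y$ trivially. So (Z) provides an $S=O(D^{d/r})$ such that no nonzero combination of these monomials vanishes at all of the points $\sum s_iy_i$ with $0\le s_i\le S$, where the $y_i$ form a basis of $Y$. We can therefore select $N$ of these points at which the values of the $N$ monomials in the $X_i/X_0$ have a nonzero determinant $\Delta\in K$.

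Expand each row of this determinant as a series in $z$. A term in which two rows contribute the same monomial in $z$ vanishes. Hence the $p$-adic valuation of $\Delta$ is at least the smallest sum of the degrees of $N$ distinct monomials in $n$ variables, which is $\gg N^{1+1/n}$. On the other hand, (H) shows that the height of $\Delta$ is $O(\log N!+NDS^2)=O(NDS^2)$. The product formula gives
\[
D^{d/n}\ll N^{1/n}\ll DS^2\ll D^{1+2d/r}.
\]
Letting $D$ grow, we find that $d/n\le1+2d/r$.
\end{proof}

\section{Mordell-Weil groups over CM fields}

In this section, $K$ is a CM field with complex conjugation $c$, and $\Ga=\Gal(\wt K/K)$. Let $v_0$ be the place of $K$ given by our embedding in $\Qpb$, and set $k=K_{v_0}$. The conjugate by $c$ of a variety or a point over $K$ is indicated by a superscript $c$. We let $S$ be a finite set of places that contains those over $p\infty$ and those of bad reduction for the abelian variety under discussion. Nothing in this section uses (Fin).

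\subsection{Deformations of Kummer classes}

Consider the homomorphism
\[
(\cO_K\ot\Zp)^\times\lra k,\qquad u\longmapsto\log u_{v_0}-\log(u^c)_{v_0}.
\]
It kills $\cO_K^\times$, since $u/u^c$ is a root of unity for every global unit $u$. By class field theory and the finiteness of the class group, it is induced by a unique continuous homomorphism $\la\colon\Ga\to k$. This $\la$ is nonzero, and $c$ acts on it by $-1$.

Let $C$ be an ordinary abelian variety over $K$, and set $V=V_pC$. For a finite commutative $\Qp$-algebra $R$ and a continuous character $\psi\colon\Ga\to R^\times$, write $V(\psi)$ for the twist of $V\ot R$ by $\psi$, and set
\[
H^1_+(V(\psi))=\ker\Bigl(H^1(G_{K,S},V(\psi))\lra\bigoplus_{v\mid p}H^1(K_v,V_v^-(\psi))\Bigr).
\]
Let $E$ be a finite extension of $k$, and let $E[\e]$ be the ring of dual numbers.

\begin{defn}
A point $P\in C(K)$ is \emph{liftable} if $\kappa(P)$ lies in the image of
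\[
H^1_+(V(1+\e\la))\lra H^1(G_{K,S},V\ot E).
\]
\end{defn}

This does not depend on $E$, and it is preserved by homomorphisms of abelian varieties.

Let $r=\rank C(K)$. Choose a free subgroup $N$ of finite index in $C^\vee(K)$, and let $T$ be the split torus of dimension $r$ with character group $N$. Let $\cG$ be the extension of $C$ by $T$ whose pushout along each $Q\in N$ has class $Q$. Its conjugate $\cG^c$ is an extension of $C^c$ by the same torus $T$.

Suppose that $(V_v^-)^{I_v}=0$ for all $v\mid p$. We then have the objects $s_v$, $\cK_v$ and $\beta_v$ that Lemma \ref{splitting} attaches to $\cG$ over $K_v$. Let $\ell$ be the retraction for $\cG$ over $k$. Let $\ell'$ be the retraction for $\cG^c$ over $k$, obtained by transport of structure from the place $cv_0$. The next proposition expresses the vanishing of the height pairing attached to $\la$ in a form suited to transcendence theory.

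\begin{prop}\label{relation}
Suppose that $(V_v^-)^{I_v}=0$ for all $v\mid p$ and that every point of $C(K)$ is liftable. There is a free subgroup $Y\subset\cG(K)$ of rank $r$ that maps injectively to $C(K)$, lies in $\cK_v$ for all $v\mid p$, and satisfies
\[
\ell(\log y)=\ell'(\log y^c)\qquad\text{for all }y\in Y.
\]
\end{prop}

\begin{proof}
We first construct $Y$. The group $\cG$ extends to a semi-abelian scheme over the $S$-integers. Set $\cK_v=\cG(\cO_v)$ for $v\notin S$, and choose any compact open subgroup $\cK_v$ of $\cG(K_v)$ for each finite $v\in S$ not over $p$. The image of $\cK_v$ in $C(K_v)$ has finite index, and it is everything if $v\notin S$. So each point of $C(K)$ has a multiple that lies in all of these images. By Hilbert's Theorem 90, this multiple lifts to $\cG(K)$, and the lift lies in $T(\mathbb A_{K,f})\prod_v\cK_v$. As ray class groups are finite, a further multiple lies in $T(K)\prod_v\cK_v$. Hence $\cG(K)\cap\prod_v\cK_v$ has image of finite index in $C(K)$. We choose $Y$ in this intersection.

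Fix $y\in Y$ with image $P$. For the rest of the proof, we extend scalars to $E$. Write $U=V_pT$ and $W=V_p\cG$, and let a subscript $\la$ denote the twist by $1+\e\la$. The module $\mathcal W=W_\la/\e U$ is the fiber product of $W$ and $V_\la$ over $V$, so we have an exact sequence
\[
0\lra\mathcal W\lra W\oplus V_\la\lra V\lra0.
\]
Let $x\in H^1_+(V_\la)$ lift $\kappa(P)$. The class $\kappa(y)$ is unramified outside $S$, and it also lifts $\kappa(P)$. There is therefore a class $w\in H^1(G_{K,S},\mathcal W)$ that maps to both $\kappa(y)$ and $x$. Let $\partial w\in H^2(G_{K,S},U)$ be its coboundary for the sequence
\[
0\lra U\stackrel{\e}{\lra}W_\la\lra\mathcal W\lra0.
\]
Since $U=\Hom(N,E(1))$, the local invariants of $\partial w$ lie in $\Hom(N,E)=\Lie T\ot_KE$, and their sum is zero. Let us compute them. The archimedean places are complex and contribute nothing.

Let $v\in S$ be finite and prime to $p$. Then $\kappa(y)_v=0$, because $\cK_v$ has an open subgroup of order prime to $p$. The kernel of $\mathcal W\to W$ is isomorphic to $V$, and $H^1(K_v,V)=0$. Thus $w_v=0$.

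Let $v\mid p$. Then $x_v$ is the image of some $x^+\in H^1(K_v,V^+_{v,\la})$. Let $w'$ be the image in $H^1(K_v,\mathcal W)$ of $s_v(x^+)\in H^1(K_v,W_\la)$, so that $\partial w'=0$. The difference $w_v-w'$ dies in $H^1(K_v,V_\la)$. It therefore comes from a class $b\in H^1(K_v,U)$, where $U=U_\la/\e U$ is the kernel of $\mathcal W\to V_\la$. In $H^1(K_v,W/s_vV_v^+)$, the class $w'$ dies, so $b$ and $\kappa(y)$ have the same image there. Lemma \ref{splitting} gives $b=\beta_v(y)$. Consequently, $\partial w_v$ is the coboundary of $\beta_v(y)$ for $0\to U\to U_\la\to U\to0$, which is $\la\cup\beta_v(y)$.

By local class field theory, the invariant of this cup product is the value of $\la$ on the unit $\beta_v(y)$, up to a sign that is independent of $v$. Summing over $v\mid p$ and using the definition of $\la$, we obtain
\[
0=\log\beta_{v_0}(y)-\log\beta_{cv_0}(y)^c=\ell(\log y)-\ell'(\log y^c).\qedhere
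\]
\end{proof}

\subsection{A bound for the rank}

\begin{thm}\label{bound}
Let $C$ be an ordinary abelian variety over $K$, and set $V=V_pC$. Suppose that
\begin{enumerate}
\item[$(1)$] $(V_v^-)^{I_v}=0$ for all $v\mid p$,
\item[$(2)$] $\Hom_K(C,C^c)=0$, and
\item[$(3)$] every point of $C(K)$ is liftable.
\end{enumerate}
Then $\rank C(K)\le c_0\dim C$.
\end{thm}

\begin{proof}
The three conditions pass to isogeny factors, so we may assume that $C$ is simple over $K$. Let $h=\dim C$, and suppose that $r=\rank C(K)$ is positive. With $\cG$ and $Y$ as in Proposition \ref{relation}, let $\cH$ be the quotient of $\cG\times\cG^c$ by the diagonal copy of $T$. It is an extension of $C\times C^c$ by $T$, of dimension $2h+r$, and its pushout along $Q\in N$ has class $(Q,-Q^c)$. We embed $Y$ in $\cH(K)$ by $y\mapsto(y,y^c)$. The image lies in a compact subgroup of $\cH(k)$.

As $\ell$ and $\ell'$ are both retractions onto $\Lie T$, their difference induces a surjection
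\[
\Lie\cH\ot_K\Qpb\lra\Lie T\ot_K\Qpb.
\]
Its kernel has dimension $2h$, and it contains $\log Y$ by Proposition \ref{relation}.

We claim that every nonzero $y\in Y$ generates a Zariski dense subgroup of $\cH$. Let $Z$ be the identity component of the closure, which is defined over $K$. The image of $Z$ in $C\times C^c$ has nonzero projection to each factor. By (2), the two factors are nonisogenous simple abelian varieties over $K$, so this image is all of $C\times C^c$. If $Z\ne\cH$, then some nonzero $Q\in N$ is trivial on $Z\cap T$. The image of $Z$ in the pushout along $Q$ then maps isomorphically onto $C\times C^c$, so the pushout splits. This is impossible, as its class is $(Q,-Q^c)$.

Proposition \ref{transcendence} now applies with $n=2h$ and $d=2h+r$. It gives $r^2\le4h(2h+r)$, which is to say that $r\le(2+2\sqrt3)h$.
\end{proof}

\subsection{Generic twists}

Let $B$ be an ordinary abelian variety over $K$, and set $V=V_pB$ and $\La=\La(\Ga)$. We call a set of finite order characters $\Ga\to\Qpb^\times$ \emph{thin} if some nonzero element of $\La$ vanishes on it. A finite union of thin sets is thin. For $\gamma\ne1$ in $\Ga$, the set of $\chi$ with $\chi(\gamma)=1$ is thin.

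For $\chi$ of order $p^t$, let $m(\chi)$ be its multiplicity in $B(\wt K)\ot\Qpb$, and let $K_\chi$ be the cyclic extension that it cuts out. The faithful characters of $\Gal(K_\chi/K)$ define an idempotent of the rational group algebra. It cuts out an isogeny factor $B_\chi$ of $\Res_{K_\chi/K}B$. This abelian variety is ordinary, it has good reduction outside $S$, and
\begin{equation}\label{twist}
\dim B_\chi=\varphi(p^t)\dim B,\qquad\rank B_\chi(K)=\varphi(p^t)m(\chi).
\end{equation}
If $E$ contains the values of $\chi$, then $V_pB_\chi\ot E$ is the direct sum of the $V(\chi^a)$ for $a\in(\Z/p^t\Z)^\times$, compatibly with the filtrations at $p$. We now verify the hypotheses of Theorem \ref{bound} for most $B_\chi$.

\begin{lem}\label{rigid}
For $\chi$ outside of a thin set, $B_\chi$ satisfies conditions $(1)$ and $(2)$ of Theorem \ref{bound}.
\end{lem}

\begin{proof}
For $v\mid p$, an open subgroup of $I_v$ acts trivially on $V_v^-$. As $v$ is infinitely ramified in the cyclotomic $\Zp$-extension, the image of this subgroup in $\Ga$ contains some $\gamma_v\ne1$. Condition (1) holds if $\chi(\gamma_v)\ne1$ for all $v\mid p$.

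Suppose next that $\Hom_K(B_\chi,B_\chi^c)\ne0$. Passing to Tate modules, we find integers $a$ and $b$ prime to $p$ such that $\chi^a(\chi^c)^{-b}$ occurs in $\Hom(V_pB,V_pB^c)\ot\Qpb$. Only finitely many characters occur there, so the order of this one divides some $p^e$ that is independent of $\chi$. Both eigenvalues of $c$ occur on $\Ga\ot\Qp$, as the cyclotomic character and $\la$ show. Choose nontrivial $\gamma_\pm\in\Ga$ with $c\gamma_\pm c^{-1}=\gamma_\pm^{\pm1}$. Then
\[
\chi(\gamma_+)^{(a-b)p^e}=\chi(\gamma_-)^{(a+b)p^e}=1.
\]
Since $p^2\nmid2a$, one of $a-b$ and $a+b$ is not divisible by $p^2$. So $\chi$ is trivial on one of the two elements $\gamma_\pm^{p^{e+1}}$.
\end{proof}

\begin{lem}\label{lift}
For $\chi$ outside of a thin set, every point of $B_\chi(K)$ is liftable. Moreover, $m(\chi)$ is bounded as $\chi$ runs over all finite order characters.
\end{lem}

\begin{proof}
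Let $\mathbb T=T_pB\ot_{\Zp}\La$, where $G_{K,S}$ acts on $\La$ through $\Ga$, and let $\mathbb T_v^-$ be its quotient corresponding to $V_v^-$. Consider the Selmer complex
\[
\mathcal C=\Cone\Bigl(\mathbf R\Ga(G_{K,S},\mathbb T)\lra\bigoplus_{v\mid p}\mathbf R\Ga(K_v,\mathbb T_v^-)\Bigr)[-1].
\]
It has bounded, finitely generated cohomology over $\La$ by \cite[Proposition 4.1.3]{LS}. A continuous character $\psi\colon\Ga\to R^\times$ maps $\La$ into a $\Zp$-order of $R$. By \cite[Proposition 3.1.3]{LS}, continuous cochains commute with derived base change to that order. Hence $\mathcal C\ot^{\mathbf L}_\La R$ is the analogous cone for $V(\psi)$, and we have a natural surjection
\[
H^1(\mathcal C\ot^{\mathbf L}_\La R)\lra H^1_+(V(\psi)).
\]

Choose $f\ne0$ in $\La$ such that every $H^i(\mathcal C)[1/f]$ is free over $\La[1/f]$. Suppose that $\chi(f)\ne0$. Then $f$ maps to a unit of $E[\e]$ under $\chi(1+\e\la)$, so
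\[
H^1(\mathcal C\ot^{\mathbf L}_\La R)=H^1(\mathcal C)\ot_\La R
\]
both for $R=E[\e]$ and for $R=E$. It follows that $H^1_+(V(\chi(1+\e\la)))$ surjects onto $H^1_+(V(\chi))$. The same is true for each $\chi^a$ with $p\nmid a$, since it is conjugate to $\chi$ over $\Qp$. By Lemma \ref{local}, the Kummer map embeds $B_\chi(K)\ot E$ in $\bigoplus_aH^1_+(V(\chi^a))$. This proves the first assertion.

Finally, represent $\mathcal C$ by a bounded above complex of finitely generated free modules. The rank of its term of degree one bounds $\dim_EH^1_+(V(\chi))$ for every $\chi$. By \eqref{twist} and the embedding just used, it also bounds $m(\chi)$.
\end{proof}

Let $K_j$ be the fixed field of $\Ga^{p^j}$ in $\wt K$.

\begin{thm}\label{generic}
Let $B$ be an ordinary abelian variety over a CM field $K$. Then $m(\chi)\le c_0\dim B$ for all $\chi$ outside of a thin set. As $j\to\infty$, we have
\[
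\rank B(K_j)\le\bigl(c_0\dim B+O(p^{-j})\bigr)[K_j:K].
\]
\end{thm}

\begin{proof}
By Lemmas \ref{rigid} and \ref{lift}, Theorem \ref{bound} applies to $B_\chi$ for all $\chi$ outside the zero set of some nonzero $f\in\La$. The first claim then follows from \eqref{twist}. The number of characters of $\Ga/\Ga^{p^j}$ at which $f$ vanishes is the $\Zp$-rank of $(\La/f)_{\Ga^{p^j}}$. By Lemma \ref{harris}, it is $O(p^{-j}[K_j:K])$. These characters have bounded multiplicity by Lemma \ref{lift}, and the second claim follows.
\end{proof}

\section{Selmer groups over $p$-adic Lie extensions}

We return to an ordinary abelian variety $A$ of dimension $g$ over an arbitrary number field $F$. Let $F_\infty$ be a $p$-adic Lie extension of $F$ with group $G$, and set $X=X(A/F_\infty)$.

\subsection{Descent}

We require only a weak control theorem, one that ignores finite groups. Let $s(L)$ be the number of primes over $p$ in a number field $L$.

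\begin{prop}\label{control}
The $\La(G)$-module $X$ is finitely generated. There is a constant $c_2$ such that, for every open subgroup $U$ of $G$ with fixed field $L$,
\[
\corank\Sel(A/L)-c_2\le\rank_{\Zp}X_U\le\corank\Sel(A/L)+c_2\,s(L).
\]
\end{prop}

\begin{proof}
Let $e=\dim G$. If $U'$ is a closed subgroup of $G$ and $M$ is a discrete $U'$-module that is cofinitely generated over $\Zp$, then $H^i(U',M)$ is cofinitely generated of corank at most $2^e\corank M$. This follows from Lazard's comparison with Lie algebra cohomology \cite{Laz}.

Let $S$ contain the places over $p\infty$, those of bad reduction, and those that ramify in $F_\infty$. By the above, the restriction map
\[
H^1(G_{L,S},A[p^\infty])\lra H^1(G_{F_\infty,S},A[p^\infty])^U
\]
has cofinitely generated kernel and cokernel, with coranks bounded independently of $U$. Let $\Sigma$ be the inverse image of $\Sel(A/F_\infty)^U$. Then $X_U$ is finitely generated over $\Zp$, and its rank differs from the corank of $\Sigma$ by a bounded amount. Taking $U$ to be pro-$p$, we get the finite generation of $X$ from Nakayama's lemma. As $\Sigma$ contains $\Sel(A/L)$, we also get the first inequality.

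The quotient $\Sigma/\Sel(A/L)$ embeds in the direct sum, over the places $w$ of $L$ above $S$, of the groups
\[
H^1(L_w,A[p^\infty])/(A(L_w)\ot\Qp/\Zp).
\]
These are finite for $w\nmid p$. Let $w\mid p$. By Lemma \ref{local}, applied over the finite layers of $F_\infty$, the image of $\Sigma$ in $H^1(L_w,A[p^\infty]^-)$ dies over $F_\infty$. It is therefore inflated from a decomposition group in $U$, and it has corank at most $2^eg$. By Lemma \ref{local} again, the image of $\Sigma$ in the summand at $w$ has corank at most $(2^e+1)g$. The second inequality follows.
\end{proof}

\subsection{The rank of the dual Selmer group}

We can now prove the main theorem.

\begin{thm}\label{main}
Suppose that \emph{(Fin)} holds and that $F_\infty$ contains $\wt K$ for a CM field $K$. Then
\[
\rank_GX(A/F_\infty)\le c_0\,g\,\frac{[F:\Q]}{[K:\Q]}.
\]
If $G$ is a torsion-free pro-$p$ group and $[K:\Q]>c_0\,g\,[F:\Q]$, then $X(A/F_\infty)$ is torsion.
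\end{thm}

\begin{proof}
Choose an open uniform subgroup $G_0$ of $\Gal(F_\infty/FK)$. Fix $m\ge0$, and let $L$ be the fixed field of $G_m$. For $j\ge0$, set $L_j=LK_j$ and $U_j=\Gal(F_\infty/L_j)$. Each $U_j$ is normal in $G_0$ and contained in $G_m$.

The Weil restriction $B=\Res_{L/K}A$ is an ordinary abelian variety of dimension $g[L:K]$ over $K$. Since $K_j/K$ is Galois, the $L$-algebra $L\ot_KK_j$ is a product of
\[
t_j=[L:K][K_j:K]/[L_j:K]
\]
copies of $L_j$. Hence $B(K_j)\cong A(L_j)^{t_j}$, and Theorem \ref{generic} gives
\[
\limsup_{j\to\infty}\frac{\rank A(L_j)}{[L_j:F]}\le c_0\,g\,\frac{[F:\Q]}{[K:\Q]}.
\]
By (Fin), the rank of $A(L_j)$ equals the corank of $\Sel(A/L_j)$. Every prime over $p$ is infinitely ramified in $\wt K$, so $s(L_j)/[L_j:F]$ tends to $0$. By Proposition \ref{control}, the displayed inequality therefore remains true with $\rank_{\Zp}X_{U_j}$ in place of $\rank A(L_j)$. Lemma \ref{harris} then yields
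\[
\rank_GX\le c_0\,g\,\frac{[F:\Q]}{[K:\Q]}+c_1p^{-m}.
\]
As $c_1$ does not depend on $m$, this proves the first assertion. Under the hypotheses of the second, $\rank_GX$ is a nonnegative integer that is less than $1$.
\end{proof}

\begin{remark}
When $X$ is torsion, Lemma \ref{harris} and Proposition \ref{control} show that the rank of $A$ over the fixed field of $G_m$ is $O(p^{(\dim G-1)m})$.
\end{remark}

Whether $X$ is torsion is unaffected by replacing $F$ with a finite extension inside $F_\infty$. We use this freely in what follows.

\begin{cor}\label{layers}
Suppose that \emph{(Fin)} holds and that $p^{n-1}\ge11g[F:\Q]$. Set $K=\Q(\mu_{p^n})$ and $L=FK$. Then $X(A/F\wt K)$ and $X(A/\wt L)$ are torsion.
\end{cor}

\begin{proof}
Let $F_\infty$ be either of the two fields, and let $F'=F(\mu_{2p})$. The group $\Gal(F_\infty/F')$ is an extension of $\Gal(F(\mu_{p^\infty})/F')\cong\Zp$ by a free $\Zp$-module of finite rank. It is therefore a torsion-free pro-$p$ group. Moreover,
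\[
[K:\Q]=(p-1)p^{n-1}\ge11(p-1)g[F:\Q]\ge\tfrac{11}2\,g\,[F':\Q],
\]
so Theorem \ref{main} applies over $F'$.
\end{proof}

\begin{cor}\label{enlarge}
Let $L_\infty$ be any $p$-adic Lie extension of $F$. There is an integer $n_0$, depending only on $L_\infty/F$ and $g$, with the following property. If \emph{(Fin)} holds, $n\ge n_0$ and $K=\Q(\mu_{p^n})$, then $X(A/L_\infty\wt K)$ is torsion.
\end{cor}

\begin{proof}
Choose a finite extension $F'$ of $F(\mu_{2p})$ inside $L_\infty(\mu_{2p})$ such that $\Gal(L_\infty(\mu_{2p})/F')$ is a torsion-free pro-$p$ group. For $n\ge2$, the group $\Gal(L_\infty\wt K/F')$ embeds in the product of this group with $\Gal(\wt K/\Q(\mu_{2p}))$, so it is again a torsion-free pro-$p$ group. Theorem \ref{main} applies over $F'$ as soon as $[K:\Q]>c_0g[F':\Q]$.
\end{proof}

\subsection{Extensions of dimension one and two}\label{small}

Finally, we pass to small quotients. Let $H$ be a closed normal subgroup of infinite index in $G$, with fixed field $F'_\infty$. The cokernel of $X_H\to X(A/F'_\infty)$ is dual to a subgroup of $H^1(H,A(F_\infty)[p^\infty])$, so it is finitely generated over $\Zp$. Therefore, if $X_H$ is a torsion $\La(G/H)$-module, then so is $X(A/F'_\infty)$.

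For a number field $L$ and a nonzero $a\in\Hom(\Gal(\wt L/L),\Qp)$, let $L_a$ be the $\Zp$-extension cut out by $a$.

\begin{cor}\label{lines}
Suppose that \emph{(Fin)} holds and that $p^{n-1}\ge11g[F:\Q]$, and set $L=F(\mu_{p^n})$. There is a nonzero polynomial function $\Phi$ on $\Hom(\Gal(\wt L/L),\Qp)$ such that, whenever $\Phi(a)\ne0$, the group $\Sel(A/L_a)$ is cotorsion and $A(L_a)$ has finite rank.
\end{cor}

\begin{proof}
The first claim follows from Corollary \ref{layers}, Lemma \ref{quotient}(b) and the observation above. A torsion module over $\La(\Zp)$ has coinvariants of bounded $\Zp$-rank, so the second follows from Proposition \ref{control}.
\end{proof}

\begin{remark}
The same proof applies to $F\wt K/L$ for $K=\Q(\mu_{p^n})$. It shows that $A$ has finite rank over $FK_a$ for all $a$ outside of a hypersurface in $\Hom(\Gal(\wt K/K),\Qp)$. This space depends on neither $A$ nor $F$, and there are only countably many pairs $(A,F)$. So all $a$ outside of a set of measure zero work at once for every ordinary pair that satisfies (Fin) and $11g[F:\Q]\le p^{n-1}$.
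\end{remark}

Let $\cE_m=\Z[\mu_{p^m},1/p]^\times$.

\begin{cor}\label{kummer}
Suppose that \emph{(Fin)} holds, and let $m$ be sufficiently large.
\begin{enumerate}
\item[$(a)$] The Selmer group of $A$ over $F(\mu_{p^\infty},\cE_m^{1/p^\infty})$ is cotorsion.
\item[$(b)$] There is a nonzero polynomial function $\Phi$ on $\cE_m\ot\Qp$ such that the Selmer group of $A$ over $F(\mu_{p^\infty},u^{1/p^\infty})$, viewed as an extension of $F(\mu_{p^m})$, is cotorsion for every $u\in\cE_m$ with $\Phi(u)\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) We may assume that $F$ contains $\mu_{2p}$. Take $K$ as in Corollary \ref{layers}, so that $X(A/F\wt K)$ is torsion. By Lemma \ref{harris} and Proposition \ref{control}, there is a finite extension $L$ of $F$ inside $F\wt K$ such that
\begin{equation}\label{half}
\corank\Sel(A/L')\le\tfrac12[L':F]
\end{equation}
for every finite layer $L'$ of $L(\mu_{p^\infty})/L$.

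We claim that $\wt K$ lies in the field $N_\infty$ generated over $K_\infty=\Q(\mu_{p^\infty})$ by the $p$-power roots of all of the groups $\cE_m$. Let $M_\infty$ be the maximal abelian pro-$p$ extension of $K_\infty$ that is unramified outside $p$. By Iwasawa \cite[Sections 7 and 8]{Iw}, the module $\mathfrak X=\Gal(M_\infty/K_\infty)$ has rank $[K:\Q]/2$ over $\La(\Gal(K_\infty/K))$, and its submodule $\Gal(M_\infty/N_\infty)$ is torsion. By Leopoldt's conjecture for the abelian field $K$ \cite{Br}, the coinvariants of $\mathfrak X$ have $\Zp$-rank $[K:\Q]/2$. The torsion submodule thus has finite image in the coinvariants, and hence trivial image in $\Gal(\wt K/K_\infty)$. This proves the claim.

For large $m$, the field $L$ is therefore contained in $F_\infty=F(\mu_{p^\infty},\cE_m^{1/p^\infty})$. The group $G=\Gal(F_\infty/F)$ is an extension of $\Zp$ by a submodule of $\Hom(\cE_m,\Zp(1))$, so it is a torsion-free pro-$p$ group. Set $U=\Gal(F_\infty/L)$ and $H=\Gal(F_\infty/L(\mu_{p^\infty}))$. As $s(L')$ is bounded in the cyclotomic tower, \eqref{half} and Proposition \ref{control} show that $\rank_{U/H}X_H\le\frac12[L:F]$. By Lemma \ref{quotient}(a),
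\[
[L:F]\rank_GX=\rank_UX\le\tfrac12[L:F].
\]
So the integer $\rank_GX$ is zero.

(b) The group $\Gal(F_\infty/F(\mu_{p^m}))$ is the semidirect product of $H'=\Gal(F_\infty/F(\mu_{p^\infty}))$ with a copy of $\Zp$ that acts through the cyclotomic character. Once $\Zp(1)$ is trivialized, Kummer theory gives a surjection $\cE_m\ot\Qp\to\Hom(H',\Qp)$. The kernel of the linear form attached to $u$ has fixed field $F(\mu_{p^\infty},u^{1/p^\infty})$. We pull back the polynomial of Lemma \ref{quotient}(b) and apply the observation that opens this subsection.
\end{proof}

\end{document}
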